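\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\def\d{\partial}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\TT{\mathbb{T}}
\def\bS{\mathbb{S}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cE{\mathcal{E}}
\def\oM{\overline{\mathcal{M}}}
\def\vir{\mathrm{vir}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Hodge integrals over singular curves]{Hodge integrals over singular curves and Hirota equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute, in all genera, the Hodge integrals of Mari\~no--Vafa type over the moduli space of pointed curves with arbitrary smoothable singularities, where Mumford's relation fails. The answer is a sum of double Hurwitz numbers depending on a parameter $u$. It has the form of the ELSV formula at $u=\infty$ and of the Goulden--Jackson--Vakil formula at $u=0$. We prove that the exponential generating series of these integrals satisfies Hirota equations. For one marked point we obtain a closed identity for the equivariant multiplicities of monomial curves, summed over all numerical semigroups.
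\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Hurwitz numbers}

Let $b=(b_1,\dots,b_n)$ be positive integers with sum $d$, and let $\nu$ be a partition of $d$ into $\ell$ parts. The double Hurwitz number $h_g(b,\nu)$ counts meromorphic functions on smooth connected curves of genus $g$ that have labelled poles of orders $b_i$, unlabelled zeros of orders $\nu_j$, and $m=2g-2+n+\ell$ prescribed simple critical values in $\C^*$. Each function has weight $1/|\mathrm{Aut}|$. We collect these numbers into the polynomial
\begin{equation}
H_{g,n}(b;u)=\sum_{\nu\vdash d}\frac{u^{\ell}}{\nu_1\cdots\nu_\ell}\,\frac{h_g(b,\nu)}{m!}.
\end{equation}

\subsection{ELSV and GJV formulas}

The highest coefficient of $H_{g,n}$ is given by the ELSV formula~\cite{ELSV}, in which $E$ is the Hodge bundle:
\begin{equation}\label{eq:elsv}
[u^d]H_{g,n}=\prod_{i=1}^n\frac{b_i^{b_i}}{b_i!}\int_{\oM_{g,n}}\frac{c(E^\vee)}{\prod_i(1-b_i\psi_i)}.
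\end{equation}
The lowest one was found by Goulden, Jackson, and Vakil~\cite[\S3]{GJV}:
\begin{equation}\label{eq:gjv}
[u^1]H_{g,n}=d^{2g-3+n}[\hbar^{2g}]\frac{\prod_i\cS(b_i\hbar)}{\cS(\hbar)},
\qquad \cS(\hbar)=\frac{\sinh(\hbar/2)}{\hbar/2}.
\end{equation}
They conjectured that~\eqref{eq:gjv} is the integral of $(1-\Lambda_2+\dots\pm\Lambda_{2g})/\prod_i(1-b_i\psi_i)$ over a space of dimension $4g-3+n$, with the classes $\Lambda_{2k}$ coming from a self-dual bundle of rank $2g$. The obvious candidate is $E\oplus E^\vee$, but on stable curves its Chern classes vanish by Mumford's relation.

Both formulas lead to the KP hierarchy, in different ways. Kazarian~\cite{Ka} showed that the exponential of the generating series of the integrals in~\eqref{eq:elsv} is a tau-function. The results of Shadrin and Zvonkine~\cite{ShZv} and of Shadrin~\cite{Sh} on~\eqref{eq:gjv} involve the linearized hierarchy instead. The absence of an exponential version is singled out in~\cite{Sh} as an obstacle to understanding the geometry.

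\subsection{Singular curves}

In this paper we admit all smoothable reduced singularities. Mumford's relation is then lost, and the whole polynomial $H_{g,n}$ becomes a single Hodge integral. In terms of the Chern roots $\rho_1,\dots,\rho_g$ of $E$, the integrand is
\begin{equation}\label{eq:omega}
\Omega(u)=\prod_{j=1}^g\frac{(1-\rho_j)(1+u+\rho_j)}{u+\rho_j}.
\end{equation}
This is Theorem~\ref{thm:main}, our main result. Its proof requires no classification of singularities and no resolution of the moduli space.

We give three applications. For $n=1$ the integral localizes to monomial curves, and we obtain identities for sums over all numerical semigroups (Theorem~\ref{thm:semi}). The expansion at $u=\infty$ computes nonlinear Hodge integrals on a compactification of $\mathcal M_{g,n}$ constructed by Smyth. The expansion at $u=0$ consists of equivariant intersection numbers on a proper stack of dimension $4g-3+n$ (Theorem~\ref{thm:X}). Their exponential generating series is a tau-function (Theorem~\ref{thm:kp}), whose first-order term in $u$ is the series studied in~\cite{Sh}.

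Our formula covers the classes~\eqref{eq:omega}, and not all polynomials in the Hodge classes. Also, the stack of Theorem~\ref{thm:X} compactifies the Hodge bundle. We make no claim about the Picard variety or the forgetful maps proposed in~\cite{GJV}.

\subsection{Earlier work}

Modulo Mumford's relation, $\Omega(u)$ is proportional to the triple Hodge class of the Mari\~no--Vafa formula~\cite{LLZ,OP04}, whose KP integrability is treated in~\cite{Al}. Hodge integrals over curves with nodes and ordinary cusps were studied in~\cite{CGRVW,CW}, by comparison along a contraction morphism from $\oM_{g,n}$. We know of no earlier computation in all genera with unrestricted singularities. Do and Lewa\'nski~\cite{DL} wrote~\eqref{eq:gjv} as an integral of Chiodo classes that depend on $b$.

The moduli problem we use comes from Smyth~\cite{Sm} and Polishchuk~\cite{Po}. The role of monomial curves goes back to Pinkham~\cite{Pi}; for the related equivariant cohomology see~\cite{LS}. We follow~\cite{ELSV} in describing functions by their principal parts. Lemma~\ref{lem:proper} is a version of a theorem of Deopurkar~\cite{De}. Proposition~\ref{prop:chern} is modelled on Lehn's formula for tautological bundles on Hilbert schemes of surfaces~\cite{Le}.

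\subsection{Hirota equations}

A series satisfies Hirota equations when it is a tau-function of the KP hierarchy. We need the following facts, see~\cite{Ok,Ka,Al}.
\begin{enumerate}
\item[(H1)] Tau-functions may be multiplied by the exponential of a linear form, and their variables may be rescaled by $p_k\mapsto c^kp_k$.
\item[(H2)] Let $M_0=\frac12\sum_{i,j\ge1}\big((i+j)p_ip_j\d_{p_{i+j}}+ijp_{i+j}\d_{p_i}\d_{p_j}\big)$. The series
\begin{equation}\label{eq:tau}
\tau=\exp(\beta M_0)\exp\Big(\frac u\beta\sum_{k\ge1}\frac{p_k}{k^2}\Big)
\end{equation}
is a tau-function, and by the cut-and-join equation
\[
\log\tau=\sum_{g\ge0,\,n\ge1}\frac{\beta^{2g-2+n}}{n!}\sum_bH_{g,n}(b;u)\,p_{b_1}\cdots p_{b_n}.
\]
\item[(H3)] Let $s=\xi+O(\xi^2)$ be a formal series. Identify linear forms in $p$ with series in $\xi$ by $p_k\leftrightarrow\xi^k$, and let $q_k$ correspond to $s^k$. Put $B=\frac12\sum B_{ij}p_ip_j$, where
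\[
\sum_{i,j\ge1}B_{ij}\xi_1^i\xi_2^j=\log\frac{s(\xi_1)^{-1}-s(\xi_2)^{-1}}{\xi_1^{-1}-\xi_2^{-1}}.
\]
Multiplication by $e^{-B}$ takes tau-functions in $p$ to tau-functions in $q$.
\end{enumerate}

\subsection{Equivariant integrals}

We work over $\C$, with rational Chow groups. Let a torus act on a separated Deligne--Mumford stack $Z$ of finite type, with proper fixed locus. By the localization theorem~\cite{EG,Kr}, every equivariant class comes from the fixed locus once the nonzero weights are inverted. Its degree there is a rational function, denoted by $\int_Z$. We use three standard properties.
\begin{enumerate}
\item[(E1)] The integral commutes with proper push-forward.
\item[(E2)] It commutes with restriction to a subtorus whose fixed locus is still proper.
\item[(E3)] Consider an equivariant affine bundle over $Z$ with no zero weights over the fixed locus. The integral of the pull-back of a class $\alpha$ is $\int_Z\alpha/e$, where $e$ is the Euler class of the associated vector bundle.
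\end{enumerate}

\section{Hodge integrals and Hurwitz numbers}

In this section we define the integrals and compute them. From now on $n\ge1$ and $2g-2+n>0$, unless stated otherwise.

\subsection{The moduli space and an explicit formula}

Consider triples $(C,x,v)$ of the following kind. The curve $C$ is reduced, connected and projective, of arithmetic genus $g$. The points $x_1,\dots,x_n\in C$ are smooth and distinct, and every irreducible component contains one of them. Finally, $v_i$ is a nonzero vector in the tangent line $\cT_i$ at $x_i$. These triples form an algebraic stack~\cite[Appendix~B]{Sm}. Let $U=U_{g,n}$ be the reduced closure of the locus of smooth curves. It is irreducible of dimension $3g-3+2n$.

The torus $\TT=(\C^*)^n$ rescales the vectors $v_i$, with weights $w_i$. Every bundle that depends only on $(C,x)$ is canonically equivariant. This applies to $\cT_i$, for which $\psi_i=-c_1(\cT_i)=w_i$, and to the Hodge bundle $E$, with fibre $H^0(C,\omega_C)=H^1(C,\cO)^\vee$. For a characteristic class $\alpha$ of $E$ we set
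\begin{equation}
\langle\alpha\rangle_{g,n}(b)=\frac1{b_1\cdots b_n}\left.\int_{U_{g,n}}\alpha\,\right|_{w_i=1/b_i}.
\end{equation}
We show in Section~\ref{sec:stable} that this is well defined, also for $\alpha=\Omega(u)$.

\begin{theorem}\label{thm:main}
For all positive integers $b_1,\dots,b_n$,
\begin{equation}\label{eq:main}
H_{g,n}(b;u)=u(1+u)^{n-1}\prod_{i=1}^n\binom{ub_i+b_i-1}{b_i-1}\cdot\langle\Omega(u)\rangle_{g,n}(b).
\end{equation}
\end{theorem}

The last factor is a rational function of $b$ and $u$, so it is completely determined by the explicit series~\eqref{eq:tau}.

For example, $U_{1,1}$ is the plane of Weierstrass cubics, with weights $4w$ and $6w$, and $\rho_1=w$. Hence
\[
\langle\Omega(u)\rangle_{1,1}(d)=\frac{(d-1)(ud+d+1)}{24(ud+1)}.
\]
For $d=2$ both sides of~\eqref{eq:main} equal $u/8+u^2/12$.

\subsection{The Hodge bundle}\label{sec:gaps}

Put $P=x_1+\dots+x_n$. Call $k\ge1$ a gap if the map $H^0(\cO(kP))\to\bigoplus_i\cT_i^{k}$ that takes leading coefficients is not onto. Equivalently, $h^1(kP)<h^1((k-1)P)$. Since $P$ is ample, $h^1(kP)$ decreases from $g$ to $0$, so there are at most $g$ gaps. Multiplying functions, we see that non-gaps are closed under addition. So if $k$ is a gap, then $j$ or $k-j$ is a gap for every $0<j<k$. This forces $k\le2g-1$.

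It follows that $\cO((2g+1)P)$ is globally generated and has no $H^1$. Thus a fixed multiple of $P$ is very ample, and $U$ is of finite type. It also follows that the principal parts of order at most $2g-1$ at the marked points surject onto $H^1(C,\cO)$. Dually, $E$ is a subbundle of a bundle with Chern roots $kw_i$, $1\le k\le 2g-1$. Therefore
\begin{equation}\label{eq:denom}
\Omega(u)\prod_{i=1}^n\prod_{k=1}^{2g-1}(u+kw_i)
\end{equation}
is a polynomial in $u$, $w$, and the Chern classes of $E$.

\subsection{Limits of smooth curves}

Let $R=\C[[\varepsilon]]$ and $K=\C((\varepsilon))$. In the valuative criteria below we make finite base changes freely. On an irreducible space we may also assume that the $K$-point lies in a given dense open set.

Call $x_i$ \emph{loose} if the normalization of its component is rational and has at most two points that lie over marked or singular points of $C$.

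\begin{lemma}\label{lem:limit}
Let $(C,x,v)$ be a $K$-point of $U$ such that $C$ is smooth and $(C,x)$ has a stable model $\cC$ over $R$. Let $k_i\in\mathbb Z$ be the valuation of $v_i$ in this model. The point extends to an $R$-point of $U$ if and only if all $k_i\ge0$. The extension is unique, and $x_i$ is loose in its special fibre if and only if $k_i>0$.
\end{lemma}

\begin{proof}
Suppose that all $k_i\ge0$. For each $i$, blow up the closed point of the section $x_i$ successively $k_i$ times. This gives a nodal model $\cC_k$ in which each $v_i$ generates the tangent line. Contract the components that carry no marked point~\cite[\S6.7]{BLR}. The result $\overline\cC_k$ is a normal surface with generically reduced special fibre. So that fibre is reduced, and $\overline\cC_k$ is an extension.

Now let $\cC'$ be any extension; it is normal. After a base change it is dominated by a nodal model that agrees with it over its smooth locus~\cite{Te}. That model maps to $\cC$. Hence $\phi\colon\cC'\dashrightarrow\cC$ is regular near each section $x_i$, and $k_i\ge0$. If $k_i=0$, then $\phi$ is birational and \'etale along $x_i$, so it is a local isomorphism. If $k_i>0$, then near $x_i$ it is a birational morphism of regular surfaces that is not a local isomorphism. It therefore factors locally through the blow-up of the image point, which lowers $k_i$ by one.

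By induction, $\cC'$ and $\overline\cC_k$ agree near all sections, hence in codimension one. Both are normal and $P$ is ample on both, so both equal $\mathrm{Proj}\bigoplus_jH^0(\cO(jP))$. This proves uniqueness.

If $k_i>0$, then $x_i$ lies on the last exceptional curve, which meets the rest of the fibre once. So $x_i$ is loose. If $k_i=0$, then $x_i$ lies on a component of the stable curve, whose special points are marked points or nodes in $\cC_k$. It remains to see that no node maps to a smooth point of the special fibre of $\overline\cC_k$. The preimage of such a point would be an unmarked tree of rational curves attached at one point. This is impossible, because every rational component in $\cC_k$ has at least two special points.
\end{proof}

\subsection{Comparison with stable curves}\label{sec:stable}

By Lemma~\ref{lem:limit}, $U$ is separated. Its automorphism groups are affine, hence finite. They are in fact trivial, since they fix a tangent vector on every component. So $U$ is an algebraic space.

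Let $N$ be the total space of $\bigoplus_i\cT_i$ over $\oM_{g,n}$. It is birational to $U$. Let $\Gamma\subset N\times U$ be the closure of the graph. Lemma~\ref{lem:limit} shows that $\Gamma$ is proper over both factors. It also shows that, on $\Gamma$, the $i$-th vector of the point of $N$ vanishes exactly where $x_i$ is loose in the point of $U$. In particular, looseness of $x_i$ is a closed condition on $U$.

A one-parameter subgroup of $\TT$ with positive weights fixes only the zero section of $N$. So its fixed locus in $\Gamma$ is proper. That locus surjects onto the fixed locus in $U$, since the fibres of $\Gamma\to U$ are proper. Hence the fixed locus in $U$ is proper, our integrals are defined, and (E2) applies to such subgroups.

Let $\alpha$ be a polynomial in the Chern classes of $E$. Denote by $\tilde\alpha\in A_*^\TT(N)=A_*(\oM_{g,n})[w]$ the push-forward of $\alpha\cap[\Gamma]$. By (E1) and (E3),
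\begin{equation}\label{eq:compare}
\langle\alpha\rangle_{g,n}(b)=\int_{\oM_{g,n}}\frac{\tilde\alpha|_{w_i=1/b_i}}{\prod_i(1-b_i\psi_i)}.
\end{equation}
This is a Laurent polynomial in $b$. For $\alpha=1$ we have $\tilde\alpha=1$, and we recover the usual intersection numbers of $\psi$-classes. Using~\eqref{eq:denom}, we can write
\begin{equation}\label{eq:Q}
\langle\Omega(u)\rangle_{g,n}(b)=\frac{Q_{g,n}(b,u)}{\prod_{i}\prod_{k=1}^{2g-1}(ub_i+k)},
\qquad Q_{g,n}\in\mathbb Q[u,b_1^{\pm1},\dots,b_n^{\pm1}].
\end{equation}

\subsection{The space of functions}

Fix $b$, and put $D=\sum b_ix_i$ and $r=2g-2+n+d$. Let $Y$ be the space of tuples $(C,x,v,f)$, where $(C,x,v)\in U$ and $f\in H^0(C,\cO(D))$ has leading coefficient $v_i^{b_i}$ at each $x_i$. Let $\bS=\C^*$ act on $f$ with a positive weight $t$ divisible by all $b_i$, and on $v_i$ with weight $w_i=t/b_i$. We do not require $f$ to deform to a smooth curve, so $Y$ may have components of excess dimension.

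We have $H^0(\cO(-x_1))=0$ and $H^1(\cO(-x_1))=H^1(\cO)$. Hence, after any base change, $H^0(\cO(D))$ is the kernel of the map of vector bundles
\[
H^0\big(\cO(D)/\cO(-x_1)\big)\to E^\vee .
\]
Fixing the leading coefficients in the source defines an affine bundle $\mathcal P\to U$. Its Chern roots are $t$ and $t-kw_i$, $1\le k<b_i$. The space $Y\subset\mathcal P$ is the zero scheme of a section of $E^\vee$ twisted by $t$. The localized Euler class of this section is a class $[Y]^\vir$ of dimension $(3g-3+2n)+(d-n+1)-g=r$. By (E1) and (E3), for a class $\alpha$ pulled back from $U$,
\begin{equation}\label{eq:virt}
\int_Y\alpha\cap[Y]^\vir=\frac{1}{t\prod_i\prod_{k=1}^{b_i-1}(t-kw_i)}\int_U\alpha\prod_{j=1}^g(t-\rho_j).
\end{equation}

\subsection{The discriminant}

The function $f$ has a pole on every component, so it defines a finite flat map $C\to\mathbb P^1$ of degree $d$. The discriminant of the algebra $f_*\cO_C$ is a divisor of degree $2g+2d-2$, and it equals $(d-n)\infty$ near $\infty$. The rest is given by a monic polynomial of degree $r$ in the coordinate $y$ on $\mathbb P^1$. We obtain an equivariant morphism
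\[
\Delta\colon Y\to\A^r,
\]
where $\A^r$ has weights $t,2t,\dots,rt$.

Suppose that $C$ has $\ell$ points and $\ell'$ branches over $y_0\in\C$, with total $\delta$-invariant $\delta$. Then $\ell'\le\ell+\delta$, and therefore
\begin{equation}\label{eq:ord}
\mathrm{ord}_{y_0}\Delta(f)=d-\ell'+2\delta\ \ge\ d-\ell+\delta .
\end{equation}

\begin{lemma}\label{lem:proper}
The morphism $\Delta$ is proper.
\end{lemma}

\begin{proof}
The space $Y$ is separated and of finite type. Take a $K$-point $(C,x,v,f)$, possibly with singular $C$, such that $\Delta(f)$ has coefficients in $R$. Let $\widetilde\cC$ be the normalization of $\mathbb P^1_R$ in the normalization of $C$. By Abhyankar's lemma, after a base change it is unramified over the generic point of the special fibre. So its special fibre is reduced. The roots of $\Delta(f)$ do not specialize to $\infty$. By purity and Abhyankar's lemma, over $\C[[\varepsilon,1/y]]$ the surface $\widetilde\cC$ is the disjoint union of the covers $z^{b_i}=1/y$.

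Let $\mathcal B\subset f_*\cO_{\widetilde\cC}$ be the subalgebra of sections that lie in $f_*\cO_C$ over $K$. The quotient has no $\varepsilon$-torsion. Hence it vanishes near $\infty$, and $\mathcal B/\varepsilon\mathcal B$ embeds in a reduced algebra. So $\mathrm{Spec}\,\mathcal B$ is a flat extension of $C$ with reduced special fibre. This fibre is connected by Zariski's connectedness theorem, and each of its components contains a pole of $f$. The sections $x_i$ are given by $z=0$, and $v_i$ is $\d_z$ up to a root of unity. Since $U$ is closed in the stack of all triples, we have constructed an $R$-point of $Y$.
\end{proof}

\subsection{Chern classes of the zero fibre}

Let $A$ be the bundle of rank $d$ on $Y$ whose fibre is the algebra of functions on the scheme $f^{-1}(0)$. The key point is that singular curves contribute nothing to the integral of a single Chern class of $A$.

\begin{proposition}\label{prop:chern}
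Let $0\le k<d$, $\ell=d-k$, and $m=r-k$. Then
\[
\int_Yc_k(A^\vee)\cap[Y]^\vir=\frac{b_1\cdots b_n}{m!\,t^m}\sum_{\nu}\frac{h_g(b,\nu)}{\nu_1\cdots\nu_\ell},
\]
where the sum is over the partitions of $d$ into $\ell$ parts.
\end{proposition}

\begin{proof}
Let $Y_k\subset Y$ be the closed locus where $f$ has at most $\ell$ distinct zeros. We first lift $c_k(A^\vee)\cap[Y]^\vir$ to a class $\mathfrak c\in A_m^\bS(Y_k)$. For $k=0$ there is nothing to do, so let $k\ge1$.

Let $\sigma\colon Y'\to Y$ parametrize the orderings $(a_1,\dots,a_d)$ of the zeros of $f$, counted with multiplicities. It is the reduced closed subspace of the $d$-th fibre power of $f^{-1}(0)$ on which the sum of the evaluations at the $a_j$ equals the trace of $A$. The map $\sigma$ is finite and surjective. The evaluations give an equivariant map $\C^d\to\sigma^*A^\vee$. Its rank is the number of distinct zeros, and its kernel depends only on which $a_j$ coincide. Choose a subspace $W\subset\C^d$ of dimension $\ell+1$ in general position with respect to these finitely many kernels. Then $W\to\sigma^*A^\vee$ fails to be injective exactly over $Y_k$.

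This map defines a section of $\sigma^*A^\vee\otimes\cO(1)$ on $Y'\times\mathbb P(W)$. Its localized Euler class, pushed forward along $\mathbb P(W)$, localizes $c_k(A^\vee)$ to $\sigma^{-1}(Y_k)$. Choose a class $\zeta\in A_r^\bS(Y')$ with $\sigma_*\zeta=[Y]^\vir$, and average it over the permutations of the $a_j$. We obtain $\mathfrak c$ by applying the localized Chern class to $\zeta$ and then applying $\sigma_*$.

By~\eqref{eq:ord}, $\Delta$ maps $Y_k$ into the space $\A^m$ of polynomials divisible by $y^k$. For dimension reasons, $\Delta_*\mathfrak c$ is a rational multiple of $[\A^m]$. The integral of $[\A^m]$ is $1/(m!\,t^m)$. We compute the multiple over the open set where $0$ is a root of order exactly $k$ and the other roots are simple. By~\eqref{eq:ord} again, a point of $Y_k$ over this set is a function on a \emph{smooth} curve, with exactly $\ell$ zeros and $m$ simple critical values. The part of $Y_k$ with zeros of type $\nu$ covers this open set with degree $b_1\cdots b_n\,h_g(b,\nu)$, where the first factor counts the choices of $v$. It remains to show that this part enters $\mathfrak c$ with multiplicity $1/(\nu_1\cdots\nu_\ell)$.

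A deformation of a function on a smooth curve, with fixed pole orders, amounts to independent deformations of its germs at the critical points. So the locus of smooth curves in $Y$ is smooth of dimension $r$. Over it $[Y]^\vir=[Y]$ and $\zeta=[Y']/d!$. Near our point, $Y$ is the product of $\A^m$ and the space $\A^k$ of $\ell$-tuples of polynomials
\[
F_j=z^{\nu_j}+e_{j,2}z^{\nu_j-2}+\dots+e_{j,\nu_j},
\]
and $A=\bigoplus_j\C[z]/(F_j)$. The construction of $\mathfrak c$ is local, so we may compute the multiplicity on this $\A^k$. There $\mathfrak c$ is a multiple of the origin, and it represents $c_k(A^\vee)$ equivariantly for the rescaling of $z$. The coefficients of $F_j$ have weights $2,\dots,\nu_j$, and the corresponding summand of $A^\vee$ has weights $0,1,\dots,\nu_j-1$. Hence the multiplicity is $\prod_j(\nu_j-1)!/\nu_j!$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

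Multiplication by $f$ gives an exact sequence
\[
0\to\cO_C\to\cO_C(D)\to\cO_{f^{-1}(0)}\to0,
\]
which is equivariant once the first term is twisted by $-t$. In equivariant K-theory, $R\Gamma(\cO_C)=1-E^\vee$ and $R\Gamma(\cO_C(D))=1-E^\vee+\sum_i\sum_{k=1}^{b_i}\cT_i^k$. Therefore
\[
\sum_{k=0}^dc_k(A^\vee)\,u^{d-k}=\frac{u}{u+t}\prod_{j=1}^g\frac{u+t+\rho_j}{u+\rho_j}\prod_{i=1}^n\prod_{k=1}^{b_i}(u+kw_i).
\]
Integrate this identity over $[Y]^\vir$ and set $t=1$. We have $c_d(A^\vee)=0$, since $A$ contains the constants. So by Proposition~\ref{prop:chern} the left side gives $b_1\cdots b_nH_{g,n}(b;u)$. By~\eqref{eq:virt} and (E2) the right side gives
\[
u(1+u)^{n-1}\prod_{i=1}^n\prod_{k=1}^{b_i-1}\frac{ub_i+k}{b_i-k}\cdot\left.\int_U\Omega(u)\,\right|_{w_i=1/b_i}.
\]
This is~\eqref{eq:main}. \qed

\section{Numerical semigroups}

In this section we take $n=1$, where the integral is a finite sum.

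\subsection{An explicit formula}

A numerical semigroup of genus $g$ is an additive submonoid $\Sigma\subset\mathbb Z_{\ge0}$ whose complement consists of $g$ numbers, called gaps. The monomial curve $C_\Sigma$ is $\mathrm{Spec}\,\C[\Sigma]$ completed by one smooth point $x$.

If $(C,x,v)\in U_{g,1}$ is fixed by $\TT$, then the ring of functions on $C\setminus x$ is graded by the pole order. So the fixed points are exactly the smoothable monomial curves. By localization,
\[
[U_{g,1}]=\sum_\Sigma c_\Sigma\,w^{1-3g}\,[C_\Sigma].
\]
The rational number $c_\Sigma$ is the equivariant multiplicity of $U_{g,1}$ at $C_\Sigma$. At a smooth point it is the inverse product of the tangent weights. We put $c_\Sigma=0$ if $C_\Sigma$ is not smoothable, and $c_\Sigma=1$ in genus $0$. Define
\[
\Phi(z;\theta,\hbar)=\exp\Big(\theta\sum_{k\ge1}\cS(k\hbar)\frac{z^k}k\Big).
\]

\begin{theorem}\label{thm:semi}
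For every integer $d\ge1$,
\begin{equation}\label{eq:semi1}
\sum_\Sigma c_\Sigma\,\hbar^{2g(\Sigma)}\prod_{\gamma\notin\Sigma}\frac{(d-\gamma)(\theta+d+\gamma)}{\theta+\gamma}
=\binom{\theta+d-1}{d}^{-1}\frac{[z^d]\Phi(z;\theta,\hbar)}{\cS(\hbar)},
\end{equation}
where the sum is over all numerical semigroups and the product is over the gaps. Moreover,
\begin{equation}\label{eq:semi2}
\sum_\Sigma c_\Sigma\,\hbar^{2g(\Sigma)}\prod_{\substack{a\in\Sigma\\ a<2g(\Sigma)}}(\theta+a)
=\exp\Big(\theta\sum_{j\ge1}\frac{(\hbar/2)^{2j}}{2j(2j+1)}\Big).
\end{equation}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:semi}}

The space $H^1(C_\Sigma,\cO)$ is spanned by the monomials whose exponents are gaps. So the Chern roots of $E$ at $C_\Sigma$ are $\gamma w$. With $\theta=ud$ we get
\begin{equation}\label{eq:onept}
\langle\Omega(u)\rangle_{g,1}(d)=d^{2g-2}\sum_{g(\Sigma)=g}c_\Sigma\prod_{\gamma\notin\Sigma}\frac{(d-\gamma)(\theta+d+\gamma)}{\theta+\gamma}.
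\end{equation}
The prefactor in~\eqref{eq:main} is $\binom{\theta+d-1}{d}$. Exchanging zeros and poles in~\eqref{eq:gjv} gives
\[
\frac{h_g((d),\nu)}{m!}=\frac{d^{2g-2+\ell}}{|\mathrm{Aut}\,\nu|}[\hbar^{2g}]\frac{\prod_j\cS(\nu_j\hbar)}{\cS(\hbar)}.
\]
Hence $H_{g,1}=d^{2g-2}[\hbar^{2g}z^d]\,\Phi/\cS$, and~\eqref{eq:semi1} follows from Theorem~\ref{thm:main}.

Next, write
\begin{equation}\label{eq:Phi}
\Phi=(1-z)^{-\theta}\exp\Big(\theta\sum_{j\ge1}\frac{(\hbar/2)^{2j}}{(2j+1)!}\sum_{k\ge1}k^{2j-1}z^k\Big).
\end{equation}
The inner sum is a polynomial in $(1-z)^{-1}$ without constant term, and its leading term is $(2j-1)!\,(1-z)^{-2j}$. With the notation $(a)_j=a(a+1)\cdots(a+j-1)$, we have
\[
\binom{\theta+d-1}{d}^{-1}[z^d](1-z)^{-\theta-j}=\frac{(\theta+d)_j}{(\theta)_j}.
\]
So the coefficients of $\hbar^{2g}$ on both sides of~\eqref{eq:semi1} are polynomials in $d$. Compare their coefficients of $d^{2g}$ and multiply by $(\theta)_{2g}$. Since all gaps are less than $2g$, the result is~\eqref{eq:semi2}. \qed

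\subsection{Examples}

The top power of $\theta$ in~\eqref{eq:semi2} gives $\sum_{g(\Sigma)=g}c_\Sigma=1/(24^gg!)$. By~\eqref{eq:compare}, this is the known value of $\int_{\oM_{g,1}}\psi^{3g-2}$.

For $g\le3$, equation~\eqref{eq:semi2} and the case $d=2$ of~\eqref{eq:semi1} determine all multiplicities:
\begin{gather*}
c_{\langle2,3\rangle}=\tfrac1{24},\qquad
c_{\langle3,4,5\rangle}=\tfrac1{720},\qquad c_{\langle2,5\rangle}=-\tfrac1{1920},\\
c_{\langle4,5,6,7\rangle}=\tfrac{11}{241920},\quad
c_{\langle3,5,7\rangle}=-\tfrac1{22680},\quad
c_{\langle3,4\rangle}=\tfrac1{103680},\quad
c_{\langle2,7\rangle}=\tfrac1{967680}.
\end{gather*}
For plane curves these values can be checked by deformation theory. At $\langle3,4\rangle$ the tangent weights are $2,5,6,8,9,12$, from the versal deformation of $E_6$, and $-1,-2$, from the locally trivial deformations. At $\langle2,5\rangle$ they are $4,6,8,10,-1$.

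\section{Intersection numbers and Hirota equations}

In this section we pass from $U_{g,n}$ to proper spaces, and rearrange the generating series following Kazarian~\cite{Ka}.

\subsection{A proper space and its generating series}

Let $V$ be the total space of $E$ over $U_{g,n}$; its points are tuples $(C,x,v,\eta)$ with $\eta\in H^0(C,\omega_C)$. Let $V^s\subset V$ be the locus where $\eta$ does not vanish identically on the component of any loose point. It is open, since looseness and the vanishing of the Taylor series of $\eta$ at $x_i$ are closed conditions. Put $X_{g,n}=[V^s/\TT]$. The group $\C^*$ acts on $X_{g,n}$ by rescaling $\eta$, and we identify its weight with $u$. Integrals over $X_{g,n}$ are $\C^*$-equivariant.

\begin{theorem}\label{thm:X}
The stack $X_{g,n}$ is an irreducible proper Deligne--Mumford stack of dimension $4g-3+n$. As power series in $u$,
\begin{equation}\label{eq:X}
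\langle\Omega(u)\rangle_{g,n}(b)=\int_{X_{g,n}}\frac{\prod_j(1-\rho_j)(1+u+\rho_j)}{\prod_i(1-b_i\psi_i)}.
\end{equation}
\end{theorem}

At $u=0$ the left side is $[u^1]H_{g,n}$, and the numerator on the right is $c(E\oplus E^\vee)$. So we recover the formula of Goulden, Jackson, and Vakil, with $\Lambda_{2k}$ equal to the Pontryagin classes of the Hodge bundle.

Put $L_a=\sum_{i\ge1}iq_{i+a}\,\d/\d q_i$, and define linear forms $T_k$ by
\begin{equation}\label{eq:T}
T_0=q_1,\qquad T_{k+1}=\big(L_0+(1+2u)L_1+u(1+u)L_2\big)T_k .
\end{equation}
Let $I_g(k_1,\dots,k_n)$ be the coefficient of $b_1^{k_1}\cdots b_n^{k_n}$ on the right side of~\eqref{eq:X}, and set
\[
G=\sum_{2g-2+n>0}\frac{\beta^{2g-2+n}(1+u)^{n-1}}{n!}\sum_{k_1,\dots,k_n}I_g(k_1,\dots,k_n)\,T_{k_1}\cdots T_{k_n}.
\]

\begin{theorem}\label{thm:kp}
The series $\exp(uG)$ satisfies Hirota equations in the variables $q_i$.
\end{theorem}

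At $u=0$ the series $G$ is, up to rescaling, the generating series of~\cite{Sh}. The first order in $u$ of Theorem~\ref{thm:kp} says that it solves the linearized KP hierarchy.

\subsection{Limits of differentials}\label{sec:diff}

Take a $K$-point of $V$ with smooth curve, and keep the notation of Lemma~\ref{lem:limit}. In a coordinate $z$ along the section $x_i$ of the stable model, write $\eta=\sum_{j\ge1}a_jz^{j-1}dz$. Put
\[
o_i(k)=\min_j(\mathrm{val}\,a_j+jk),\qquad k\ge0.
\]
On $\overline\cC_k$ a coordinate along $x_i$ is $z/\varepsilon^{k_i}$. So $o_i(k_i)$ is the order of $\eta$ along the component through $x_i$. The surface is normal, so $\eta$ extends to a section of its dualizing sheaf if and only if all $o_i(k_i)\ge0$.

If $\eta\ne0$, the function $o_i$ is piecewise linear, strictly increasing and unbounded. If $\eta=0$, it is $+\infty$. Let $\kappa_i$ be the least $k\ge0$ with $o_i(k)\ge0$. After a base change it is an integer. By Lemma~\ref{lem:limit}, our point has a limit in $V$ if and only if $k_i\ge\kappa_i$ for all $i$.

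If $k_i>\kappa_i$, then in the limit $x_i$ is loose and $\eta$ vanishes on its component. If $k_i=\kappa_i$, then either $k_i=0$ and $x_i$ is not loose, or $o_i(k_i)=0$ and $\eta$ does not vanish on that component. Thus the limit lies in $V^s$ if and only if $k_i=\kappa_i$ for all $i$.

This can be achieved by rescaling $v$, uniquely up to $\TT(R)$. Since $V$ is separated, $X_{g,n}$ is proper. Its diagonal is proper and affine, hence finite, so it is a Deligne--Mumford stack.

\subsection{Polynomial parts}\label{sec:parts}

Let $N_X$ be the total space of $\bigoplus_i\cT_i$ over $X_{g,n}$. It contains $V^s$ as the locus where all vectors are nonzero. By Section~\ref{sec:diff}, a $K$-point with smooth curve has a limit in $N_X$ exactly when it has one in $V$. So the closure of the graph of $N_X\dashrightarrow V$ is proper over both spaces. Let $\alpha$ be a polynomial in $u$ and the Chern classes of $E$. Integrate it over $V$, equivariantly for $\TT\times\C^*$. Using (E3) for $V\to U$ and arguing as for~\eqref{eq:compare}, we get
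\[
\Big\langle\frac{\alpha}{\prod_j(u+\rho_j)}\Big\rangle_{g,n}(b)=\int_{X_{g,n}}\frac{\tilde\alpha|_{w_i=1/b_i}}{\prod_i(1-b_i\psi_i)},
\qquad\tilde\alpha\in A_*^{\C^*}(X_{g,n})[w].
\]
Restriction to $V^s$ shows that $\tilde\alpha|_{w_i=\psi_i}=\alpha\cap[X_{g,n}]$.

Expand both sides in $u$, and let $[\ \cdot\ ]_+$ delete all monomials that contain a negative power of some $b_i$. Since $[b^{-j}/(1-b\psi)]_+=\psi^j/(1-b\psi)$, we obtain
\begin{equation}\label{eq:plus}
\Big[\Big\langle\frac{\alpha}{\prod_j(u+\rho_j)}\Big\rangle_{g,n}\Big]_+=\int_{X_{g,n}}\frac{\alpha}{\prod_i(1-b_i\psi_i)}.
\end{equation}

The locus $\eta=0$ in $X_{g,n}$ parametrizes the curves without loose points. By Lemma~\ref{lem:limit}, it is Smyth's compactification $\oM{}^{\,\mathrm{Sm}}_{g,n}$, in which all unmarked components are contracted~\cite[Example~1.12]{Sm}. The same argument, with $U$ in place of $V$ and all $\kappa_i=0$, gives
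\begin{equation}\label{eq:smyth}
\big[\langle\alpha\rangle_{g,n}\big]_+=\int_{\oM{}^{\,\mathrm{Sm}}_{g,n}}\frac{\alpha}{\prod_i(1-b_i\psi_i)}.
\end{equation}
So Theorem~\ref{thm:main} computes these integrals for every coefficient $\alpha$ of the expansion of $\Omega(u)$ in $1/u$. The leading coefficient is $c(E^\vee)$. Comparing with~\eqref{eq:elsv}, we see that the linear Hodge integrals on Smyth's space equal those on $\oM_{g,n}$. The nonlinear ones differ in general. For example, $(\rho_1^2+\rho_2^2)\psi^2$ vanishes on $\oM_{2,1}$, while on Smyth's space it has degree $\frac5{720}-\frac{10}{1920}=\frac1{576}$.

\subsection{Absence of negative powers}

\begin{lemma}\label{lem:nopole}
The numerator $Q_{g,n}$ in~\eqref{eq:Q} is a polynomial.
\end{lemma}

\begin{proof}
For $n=1$ this follows from~\eqref{eq:onept}. For $n\ge2$ we use the operators $\cE_k(\hbar)$ of Okounkov and Pandharipande~\cite[\S2]{OP06}, acting on polynomials in $p$, with $\deg p_j=j$. The operator $\cE_k$ lowers the degree by $k$. Its matrix elements are power series in $\hbar$, except for a simple pole when $k=0$. Moreover,
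\[
e^{-\beta M_0}\,b\d_{p_b}\,e^{\beta M_0}=\cE_b(\beta b),\qquad
[\cE_k(\hbar),p_j]=j\hbar\,\cS(j\hbar)\,\cE_{k-j}(\hbar).
\]
By~\eqref{eq:tau}, the derivative $\d_{p_{b_1}}\cdots\d_{p_{b_n}}\tau$ at $p=0$ is therefore the constant term of $\mathcal A(b_n)\cdots\mathcal A(b_1)\,1$, where
\[
\mathcal A(b)=\frac1b\sum_{k\ge-b}[z^{b+k}]\Phi(z;ub,\beta b)\cdot\cE_{-k}(\beta b).
\]
In $\mathcal A(b_1)$ only the terms with $0\le k\le b_2+\dots+b_n$ contribute. The term with $k=0$ multiplies $1$ by a scalar. It adds only a constant to $\d_{p_{b_1}}\log\tau=\d_{p_{b_1}}\tau/\tau$, so it does not affect $H_{g,n}$.

Fix $g$ and positive integers $b_2,\dots,b_n$, and write $b=b_1$, $\theta=ub$. By~\eqref{eq:Phi}, $H_{g,n}$ is a fixed finite combination, with coefficients in $\mathbb Q[b,u]$, of the expressions $e_{0,k}$ and $\theta e_{j,k}$ with $j,k\ge1$, where
\[
e_{j,k}=\frac1b[z^{b+k}](1-z)^{-\theta-j}=\binom{\theta+b-1}{b-1}\frac{\theta\,(\theta+b)_{j+k}}{b^2\,(\theta)_j\,(b+1)_k}.
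\]
After division by the binomial coefficient, each of these expressions is a rational function regular at $b=0$, because $\theta(\theta+b)=u(1+u)b^2$. By Theorem~\ref{thm:main}, the coefficients of the negative powers of $b_1$ in $Q_{g,n}$ vanish at all positive integers $b_2,\dots,b_n$. So they vanish identically, and the same holds for the other $b_i$ by symmetry.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:X} and~\ref{thm:kp}}

The first assertion of Theorem~\ref{thm:X} follows from Section~\ref{sec:diff}, since $V$ is irreducible of dimension $4g-3+2n$. By Lemma~\ref{lem:nopole}, the expansion of $\langle\Omega(u)\rangle_{g,n}$ in $u$ has no negative powers of $b$. So~\eqref{eq:plus} gives~\eqref{eq:X}.

For Theorem~\ref{thm:kp} we apply (H3) to the change of variables given by
\[
\xi=z(1-z)^u,\qquad s=\frac{z}{1-(1+u)z}.
\]
Lagrange inversion and differentiation give
\[
\sum_{b\ge1}\binom{ub+b-1}{b-1}\xi^b=s,\qquad
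\xi\frac{d}{d\xi}=(1+us)\big(1+(1+u)s\big)\,s\frac{d}{ds}.
\]
Therefore $\sum_b\binom{ub+b-1}{b-1}b^kp_b$ is the form $T_k$ of~\eqref{eq:T}. By Theorems~\ref{thm:main} and~\ref{thm:X}, the terms of $\log\tau$ with $2g-2+n>0$ add up to $uG$.

The term with $(g,n)=(0,1)$ is linear in $p$. For $(g,n)=(0,2)$ we use the following result of~\cite[\S5]{GJV}. If a zero of order $k$ has weight $a_k$ and $\xi=z\exp(-\sum a_kz^k)$, then the generating series of the numbers $h_0((b_1,b_2),\nu)/m!$ in the variables $\xi_1,\xi_2$ is
\[
\log\frac{z_1^{-1}-z_2^{-1}}{\xi_1^{-1}-\xi_2^{-1}}.
\]
In our case $a_k=u/k$, and $s^{-1}-z^{-1}$ is a constant. So this term is exactly the form $B$ of (H3). The theorem now follows from (H1)--(H3). \qed

\subsection{Intersections of $\psi$-classes}

We finish with a statement that involves no Hodge classes. Put $\overline T_k=(L_1+uL_2)^kq_1$ and
\[
F=\sum_{2g-2+n>0}\frac{\beta^{2g-2+n}}{n!}\sum_{k_1,\dots,k_n}\int_{X_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}\cdot\overline T_{k_1}\cdots\overline T_{k_n}.
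\]

\begin{theorem}
The series $\exp(uF)$ satisfies Hirota equations in the variables $q_i$.
\end{theorem}

\begin{proof}
In Theorem~\ref{thm:kp} substitute $u\mapsto cu$, $\beta\mapsto c^2\beta$, $q_i\mapsto c^{-i}q_i$. Then $T_k$ becomes $c^{-k-1}(\overline T_k+O(c))$. Take the part of the numerator in~\eqref{eq:X} of degree $e$ in $u$ and $\rho$. Its integral against $\prod_i\psi_i^{k_i}$ is proportional to $u^{e+\sum k_i-(4g-3+n)}$. Adding up the exponents, we find that its contribution to $uG$ is of order $c^e$. So $uG$ tends to $uF$ as $c\to0$.
\end{proof}

At $u=0$ we have $\overline T_k=k!\,q_{k+1}$, and for $\beta=1$ the series $F$ becomes the one considered in~\cite{ShZv,Sh}. That series is thus the tangent vector, at the trivial tau-function, to a family of tau-functions of intersection numbers.

\end{document}
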